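\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{defn}{\bf Definition}[section]
\newenvironment{proof}{\noindent{\em Proof.}}{\quad \hfill$\Box$\vspace{2ex}}
\numberwithin{equation}{section}
\def\bR{\mathbb R}
\def\be{\mathbf e}
\def\cW{\mathcal W}

\begin{document}
\title{\bf Sharp Endpoint Decay of Multilinear Oscillatory Integrals with Smooth Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the endpoint multilinear van der Corput inequality for every smooth phase $S$ with $|\partial^\alpha S|\geq1$, where $\alpha$ is any multi-index with at least three nonzero entries. The decay is $|\lambda|^{-1/|\alpha|}$, with no loss, and it is stable under perturbations of $S$. For polynomial phases we also obtain a global damped estimate which is uniform in the coefficients. For these multi-indices, it removes the logarithmic factors from the estimates of Phong, Stein and Sturm.
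\end{abstract}

\section{Introduction}

\hspace{.5cm}The object of this paper is the multilinear form
\begin{equation}\label{form}
\Lambda_\lambda(f_1,\dots,f_d)=\int_{[0,1]^d}e^{i\lambda S(x)}\prod_{j=1}^d f_j(x_j)\,dx,
\end{equation}
where $\lambda\in\bR$ and $S$ is a real-valued smooth function. Let $\alpha$ be a multi-index with at least two nonzero entries, and put
\begin{equation}\label{exponents}
n=|\alpha|,\qquad \frac1{p_j}=1-\frac{\alpha_j}{n},\quad 1\le j\le d.
\end{equation}
If $|\partial^\alpha S|\geq1$, the natural analogue of van der Corput's lemma is the endpoint inequality
\begin{equation}\label{endpoint}
|\Lambda_\lambda(f_1,\dots,f_d)|\le C|\lambda|^{-1/n}\prod_{j=1}^d\|f_j\|_{p_j}.
\end{equation}

For $d=2$, this is an $L^p$ estimate for a one-dimensional oscillatory integral operator. The nondegenerate case is due to H\"ormander \cite{H}. Sharp $L^2$ estimates were proved by Phong and Stein \cite{PS} for analytic phases, and by Rychkov \cite{R} and Greenblatt \cite{G1} for smooth ones. The endpoint $L^p$ estimates were proved by Shi and Yan \cite{SY} for homogeneous polynomials and by Xiao \cite{X} for analytic phases; see also \cite{Y}, \cite{SXY} and \cite{Shi}.

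Much less is known when $\alpha$ involves three or more variables. Carbery, Christ and Wright \cite{CCW} initiated the study of such estimates under a lower bound on one derivative, with exponents that are in general not sharp. For polynomial phases on bounded algebraic domains, Phong, Stein and Sturm \cite{PSS} proved (\ref{endpoint}) with an additional power of $\log(2+|\lambda|)$. Their estimate for the associated sublevel set operator also contains a logarithm when $d\geq3$. Related results were obtained by Carbery and Wright \cite{CW}. Under further nondegeneracy conditions, sharp estimates are due to Greenblatt \cite{G2} and, for large exponents $p_j$, to Gilula, Gressman and Xiao \cite{GGX}; see also Christ \cite{Ch}. For a general smooth phase, one can apply \cite{PSS} to Taylor polynomials on small cubes, but this costs a factor $|\lambda|^{\epsilon}$.

To our knowledge, it has remained open whether (\ref{endpoint}) holds without loss for such $\alpha$, even for polynomials. Our main result shows that it holds for all smooth phases.

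\begin{theorem}\label{main}
Suppose that $\alpha$ has at least three nonzero entries. There is an integer $N=N(\alpha)$ with the following property. If $S$ is real-valued,
$$\|S\|_{C^N([-1,2]^d)}\le M\qquad\textrm{and}\qquad |\partial^\alpha S|\geq1\ \textrm{ on }[0,1]^d,$$
then {\rm(\ref{endpoint})} holds with a constant depending only on $\alpha$ and $M$. One can take $N=n+1$ unless the nonzero entries of $\alpha$ are $1,1,2$.
\end{theorem}

The decay rate is sharp whenever $\alpha$ is a vertex of the reduced Newton polyhedron of $S$, and in general no $p_j$ can be lowered; see $\S$7. For polynomials there is a global version, in which rough cut-off functions are allowed.

\begin{theorem}\label{poly}
Let $\alpha$ be as in Theorem {\rm\ref{main}} and let $S$ be a real polynomial of degree at most $A$. Suppose that $a$ is a real semialgebraic function of complexity at most $A$ and that $|a|\le|\partial^\alpha S|^{1/n}$. Then
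\begin{equation*}
\Big|\int_{\bR^d}e^{iS(x)}a(x)\prod_{j=1}^df_j(x_j)\,dx\Big|\le C\prod_{j=1}^d\|f_j\|_{p_j}
\end{equation*}
for bounded functions $f_j$ of compact support, where $C$ depends only on $\alpha$ and $A$.
\end{theorem}

Let $\Omega$ be a semialgebraic set on which $|\partial^\alpha S|\geq1$. With the phase $\lambda S$ and $a=|\lambda|^{1/n}\chi_\Omega$, Theorem \ref{poly} is the estimate of \cite{PSS} for the index $\alpha$ without the logarithm. We make no endpoint claim for multi-indices with exactly two nonzero entries, for which the problem is bilinear.

Our argument resembles the damping method of Shi and Yan \cite{SY}, whom we follow in stating our polynomial estimate for a damped family. They reach a vertex of the Newton polygon by using a damping factor adapted to that vertex instead of the full Hessian. One power of this factor gives an oscillatory estimate, and a critical negative power gives a kernel which just fails to be integrable. They pass this borderline by a variant of the Hardy space or, in the simplest case, by a change of measure. For polynomial phases we construct a damping factor adapted to $\alpha$ from the logarithmic derivatives of all derivatives of $S$. For smooth phases we use the $d$ factors $\partial^{\alpha-\be_j}S$, where $\be_j$ is the $j$th unit vector. Where the $j$th factor is large, induction on $|\alpha|$ gives an oscillatory estimate, and the reciprocal of this factor is in weak $L^1$ as a function of $x_j$. We pass the borderline by rearranging each $f_j$ on every dyadic interval separately. No resolution of singularities is needed, and this allows us to treat smooth phases in any dimension.

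In $\S$2 we collect some lemmas, and $\S$3 treats the bilinear forms with which the induction begins. Damped forms with polynomial phases are studied in $\S$4, where Theorem \ref{poly} is proved. The estimates below the endpoint are given in $\S$5, and the proof of Theorem \ref{main} in $\S$6. Applications to sublevel sets and Newton polyhedra are in $\S$7. We always assume $\lambda>0$. The letters $C$ and $c$ denote positive constants depending only on the fixed parameters of the statement being proved. We write $u\approx v$ for $cu\le v\le Cu$, and $\langle t\rangle=\max\{t,1/t\}$ for $t>0$.

\section{Some Auxiliary Lemmas}

\hspace{.5cm}The first lemma is a multilinear form of Schur's test. By a \emph{line} we always mean a line parallel to a coordinate axis.

\begin{lemma}\label{schur}
Let $\{R\}$ be a countable indexed family of nonempty measurable product sets $R=R_1\times\dots\times R_d$, with weights $G_R\geq0$. If
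$\sum_{R:\,R\cap\ell\neq\emptyset}G_R\le B$
for every line $\ell$, then, with $p_j$ as in {\rm(\ref{exponents})},
$$\sum_RG_R\prod_j\|f_j\|_{L^{p_j}(R_j)}\le B\prod_j\|f_j\|_{p_j}.$$
\end{lemma}

\begin{proof}
Since $1/p_j=\sum_{i\neq j}\alpha_i/n$, H\"older's inequality bounds the left side by
$$\prod_i\Big(\sum_RG_R\prod_{j\neq i}\int_{R_j}|f_j|^{p_j}\Big)^{\alpha_i/n}.$$
By the assumption for lines in the direction $\be_i$, the $i$th sum is at most $B\prod_{j\neq i}\|f_j\|_{p_j}^{p_j}$.
\end{proof}

The next lemma plays the role of the change of measure in \cite{SY}. Its important feature is the monotonicity (iii).

\begin{lemma}\label{rank}
Let $f$ be bounded and measurable on $[0,1]$, and let $1\le p<\infty$. Up to a null set, every dyadic interval $I\subset[0,1]$ has a partition into sets $E_\nu(I)$, indexed by the integers $\nu$ with $2^\nu\le|I|$, such that

{\rm(i)} $|E_\nu(I)|=2^{\nu-1}$;

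{\rm(ii)} $2^{\nu/p}\sup_{E_\nu(I)}|f|\le4\|f\|_{L^p(E_{\nu-1}(I))}$;

{\rm(iii)} if $I\subset I'$ and $E_\nu(I)\cap E_{\nu'}(I')\neq\emptyset$, then $\nu\le\nu'$.
\end{lemma}

\begin{proof}
For $x\in I$ put
$$\sigma_I(x)=\big|\{t\in I:|f(t)|>|f(x)|\}\big|+\big|\{t\in I:|f(t)|=|f(x)|,\ t\le x\}\big|.$$
This map from $I$ to $[0,|I|]$ is measure preserving; see Ryff \cite{Ry}. Let $E_\nu(I)=\{2^{\nu-1}<\sigma_I\le2^\nu\}$. Then (i) is clear. The values of $|f|$ on $E_\nu(I)$ do not exceed those on $E_{\nu-1}(I)$, which gives (ii). Finally $\sigma_I\le\sigma_{I'}$ on $I$, which gives (iii).
\end{proof}

\begin{lemma}\label{vdc}
{\rm(van der Corput, \cite{St})} Let $\psi$ be real-valued with $|\psi^{(k)}|\geq t>0$ on a bounded interval $J$. If $k=1$, assume also that $\psi'$ is monotone. Then
$$\Big|\int_Je^{i\psi}a\Big|\le C_kt^{-1/k}\big(\sup|a|+{\rm Var}_J(a)\big).$$
\end{lemma}

A set is \emph{semialgebraic of complexity at most $A$} if it is a Boolean combination of at most $A$ sets $\{q>0\}$, with polynomials $q$ of degree at most $A$. For a function, the same term refers to its graph. We shall use the following standard facts, in which $C$ depends only on $A$ and the dimension; see \cite{BCR}. Such a set meets a line in at most $C$ intervals or points. Such a function of one variable has at most $C$ intervals of monotonicity. Such a set in the plane has at most $C$ connected components, and their boundaries lie in a union of at most $C$ monotone arcs, which may be horizontal or vertical.

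\section{Certain Bilinear Forms}

\hspace{.5cm}In this section $I\times J$ is a bounded rectangle, and $\partial_x\partial_y^lS$ is continuous with $|\partial_x\partial_y^lS|\geq h>0$ on it. Let $E\subset I$ and $F\subset J$ have positive measure, and let $|f|\le\chi_E$ and $|g|\le\chi_F$. We study the inequality
\begin{equation}\label{bil}
\Big|\int\!\!\int e^{i\lambda S(x,y)}f(x)g(y)\,dxdy\Big|\le C|E||F|X^{-s},\qquad X=\lambda h|E||F|^l.
\end{equation}
It is trivial when $X\le1$. Hence, if it holds for one $s>0$, it holds for all smaller positive $s$.

\begin{theorem}\label{bilinear}
The inequality {\rm(\ref{bil})} holds in each of the following cases:

{\rm(i)} $l=1$, $s\le1/2$, and $|\partial_y^kS_{xy}|\le Ah|J|^{-k}$ for $k=0,1,2$;

{\rm(ii)} $l=2$ and $s\le1/4$;

{\rm(iii)} $l\geq3$ and $s<1/(l+1)$.\\
The constant depends only on $l$, $s$ and, in {\rm(i)}, on $A$. For $l=2$ and all $f\in L^{4/3}(I)$, we also have
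\begin{equation}\label{L43}
\Big\|\int_Ie^{i\lambda S(x,\cdot)}f(x)\,dx\Big\|_{L^2(J)}\le C(\lambda h)^{-1/4}\|f\|_{4/3}.
\end{equation}
\end{theorem}

\begin{proof}
The first two cases are classical. In (i), extend $S$ across the endpoints of $J$ by its cubic Taylor polynomials in $y$. The assumptions persist, with other constants, on the dilate $(1+c)J$. Insert a smooth cut-off adapted to this interval. After two integrations by parts, the $TT^*$ kernel is bounded by $C|J|(1+\lambda h|J||x-x'|)^{-2}$. So the $L^2$ norm is at most $C(\lambda h)^{-1/2}$. For $l=2$, Lemma \ref{vdc} bounds the $TT^*$ kernel by $C(\lambda h|x-x'|)^{-1/2}$. The Hardy--Littlewood--Sobolev inequality gives (\ref{L43}), and (ii) follows.

For (iii) we use the broad--narrow decomposition of Bourgain and Guth \cite{BG}, on intervals determined by $F$. We may assume $s\geq1/(2l)$. By dilation, we also assume $|E|=|F|=\lambda=1$, so that $h=X$. For an interval $U\subset J$ write
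$$T_U(x)=\int_Ue^{iS(x,y)}g(y)\,dy,\qquad G_U(x,x')=\int_Ue^{i(S(x,y)-S(x',y))}dy.$$
We claim that if ${\rm dist}(U_1,U_2)\geq u>0$ and $t=X|x-x'|>0$, then
\begin{equation}\label{gram}
|G_{U_1}G_{U_2}|\le Cu^2(tu^l)^{-4s}.
\end{equation}
By a dilation in $y$, it suffices to take $u=1$. The phase $\psi=S(x,\cdot)-S(x',\cdot)$ satisfies $|\psi^{(l)}|\geq t$ on $J$. If $t\le1$, Lemma \ref{vdc} gives the bound $Ct^{-2/l}\le Ct^{-4s}$.

Let $t>1$, and let $c_0>0$ be small. Let $k_i\in\{1,\dots,l\}$ be the least integer such that $\max_{1\le k\le k_i}|\psi^{(k)}|\geq c_0t$ at every point of $U_i$. By Rolle's theorem, $U_i$ splits into at most $C$ intervals on each of which $\psi'$ is monotone and one of these derivatives is at least $c_0t$ in modulus. Thus $|G_{U_i}|\le Ct^{-1/k_i}$.

Suppose $k_1+k_2\geq l+2$. Choose integers $1\le b_i\le k_i-1$ with $b_1+b_2=l$, and points $y_i\in U_i$ with $|\psi^{(k)}(y_i)|<c_0t$ for $1\le k\le b_i$. Consider the divided difference of $\psi'$ at the nodes $y_1,y_2$ with multiplicities $b_1,b_2$. Since $|y_1-y_2|\geq1$, its modulus is at most $Cc_0t$. But it is a value of $\psi^{(l)}/(l-1)!$, which is a contradiction for small $c_0$. Hence $k_1+k_2\le l+1$. Therefore $1/k_1+1/k_2\geq4/(l+1)\geq4s$, and (\ref{gram}) follows.

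Fix a large integer $K$. Divide $J$ into $K$ intervals containing equal parts of the measure of $F$, and iterate. An interval of generation $k$ meets $F$ in measure $u=K^{-k}$. Call $U_1,U_2$ a \emph{pair} if they have the same parent and are not adjacent. There are at most $K/u$ pairs of generation $k$, and each has ${\rm dist}(U_1,U_2)\geq u$. Let $M_k=\max|T_U|$ and $B_k=\max|T_{U_1}T_{U_2}|^{1/2}$, the maxima being over the intervals and the pairs of generation $k$. Comparing each child of an interval with the child for which $|T_U|$ is largest, we get $M_{k-1}\le3M_k+KB_k$. As $M_k\le K^{-k}$, it follows that
$$|T_J|\le K\sum_{k\geq1}3^kB_k.$$
For a pair and a set $E'\subset E$, duality, the Cauchy--Schwarz inequality on $U_1\times U_2$ and (\ref{gram}) give
$$\int_{E'}|T_{U_1}T_{U_2}|\le u\Big(\int_{E'}\int_{E'}|G_{U_1}G_{U_2}|\Big)^{1/2}\le Cu^2(Xu^l)^{-2s}|E'|^{1-2s},$$
since $4s<1$. Hence $\int_{E'}|T_{U_1}T_{U_2}|^{1/2}\le Cu(Xu^l)^{-s}|E'|^{1-s}$. Partition $E$ according to the pair which attains $B_k$. By H\"older's inequality,
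$$\int_EB_k\le Cu(Xu^l)^{-s}(K/u)^s=CK^sX^{-s}K^{-k(1-(l+1)s)},$$
with $C$ independent of $K$. We choose $K$ with $K^{1-(l+1)s}\geq6$ and sum over $k$.
\end{proof}

The exponent $1/4$ in (ii) is exactly borderline for $\alpha=(1,1,2)$. For this index only, we need to improve it when $E$ is small. From now on $\eta=10^{-4}$.

\begin{theorem}\label{small}
Let $\|S\|_{C^N([-1,2]^2)}\le M$ with $N=10^6$, and let $\lambda$ be large in terms of $M$. Suppose that $I\times J\subset[0,1]^2$ is a dyadic square of side $r\geq\frac12\lambda^{-\eta/100}$ on which $|S_{xyy}|\geq r$. If $|E|\le\lambda^{-\eta}$, then {\rm(\ref{bil})} holds with $l=2$, $h=r$ and $s=\frac14+\frac\eta8$.
\end{theorem}

\begin{proof}
We may assume $S_{xyy}\geq r$ and $1\le X\le\lambda$. Put $b=|F|X^{-1/3}$, so that $b\geq\lambda^{-1}$. Divide $I$ into dyadic intervals $U$ of length $\rho\approx\lambda^{-\eta/2}$. On each of them there is a function $\gamma$ such that
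\begin{equation}\label{gamma}
\frac{S_{xy}(x,y)}{y-\gamma(x)}\geq\frac r2\quad(x\in U,\ y\in J,\ y\ne\gamma(x)),\qquad|\gamma^{(k)}|\le Cr^{-2k}\quad(1\le k\le10^5).
\end{equation}
Indeed, if $S_{xy}$ has no zero in $U\times J$, we let $\gamma$ be the appropriate endpoint of $J$. Otherwise we define $\gamma$ by $S_{xy}(x,\gamma(x))=0$. This function has slope $O(1/r)$, and $\rho/r^2$ is small. So it exists on all of $U$ and stays within $cr$ of $J$, where $S_{xyy}\geq r/2$.

By (\ref{gamma}), the Taylor polynomial $\widetilde\gamma$ of $\gamma$ of degree $10^5-1$ satisfies $|\gamma-\widetilde\gamma|\le C\lambda^{-4}\le b/2$ on $U$. The region $|y-\widetilde\gamma(x)|\le b$ contributes at most $2|E||F|X^{-1/3}$ to (\ref{bil}). The two remaining regions are treated alike, so we consider $y>\widetilde\gamma(x)+b$.

Split each $U$ into intervals on which $\widetilde\gamma$ is monotone. After writing $f$ as a sum of at most $C$ functions, we may assume that it is supported in a family of such intervals whose mutual distances are at least $\rho$. Let $G(x,x')$ be the integral of $e^{i\lambda(S(x,y)-S(x',y))}$ over those $y\in J$ with $y>\max\{\widetilde\gamma(x),\widetilde\gamma(x')\}+b$. We always have $|G|\le C(\lambda r|x-x'|)^{-1/2}$. If $x$ and $x'$ lie in the same interval, then $S_{xy}(t,y)\geq rb/4$ for these $y$ and all $t$ between $x$ and $x'$. In this case we also have $|G|\le C(\lambda rb|x-x'|)^{-1}$, and therefore $|G|\le Cb^{-1/2}(\lambda r|x-x'|)^{-3/4}$. It follows that
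\begin{align*}
\int\!\!\int|G(x,x')f(x)f(x')|\,dxdx'&\le C|E|^2\big(b^{-1/2}(\lambda r|E|)^{-3/4}+(\lambda r\rho)^{-1/2}\big)\\
&=C|E|^2|F|\big(X^{-7/12}+X^{-1/2}(|E|/\rho)^{1/2}\big).
\end{align*}
Since $|E|/\rho\le CX^{-\eta/2}$, the Cauchy--Schwarz inequality in $y$ finishes the proof.
\end{proof}

\section{Damped Multilinear Forms with Polynomial Phases}

\hspace{.5cm}If $\alpha_j=0$, then $p_j=1$ and we can freeze $x_j$. In the proofs of Theorems \ref{main} and \ref{poly} we therefore assume $d\geq3$ and $\alpha_j\geq1$ for all $j$.

Let $S$ be a real polynomial of degree at most $A$ with $\partial^\alpha S\not\equiv0$. Let $\mathcal P$ be the set of all $\partial^\gamma S$ which are not identically zero, and let $V$ be the set where no member of $\mathcal P$ vanishes. The complement of $V$ is null. On $V$ define $\delta=(\delta_1,\dots,\delta_d)$ and the damping factor $D$ by
\begin{equation}\label{damping}
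\frac1{\delta_j(x)}=\max_{q\in\mathcal P}\frac{|\partial_jq(x)|}{|q(x)|},\qquad D(x)=|\partial^\alpha S(x)|\,\delta(x)^\alpha.
\end{equation}
Here $0<\delta_j<\infty$, because $\partial_jS\in\mathcal P$.

\begin{theorem}\label{damped}
Let $0<z<\frac3{2n}$. Then the conclusion of Theorem {\rm\ref{poly}} holds, with a constant $C(\alpha,A,z)$, for every real semialgebraic $a$ of complexity at most $A$ which satisfies $|a|\le D^z\delta^{-\alpha/n}$ on $V$.
\end{theorem}

\noindent{\bf Remark.} Theorem \ref{poly} is the case $z=1/n$, which is an interior point of this range. The reason is that three different mixed second derivatives produce oscillation.\\

\begin{proof}
By iterating (\ref{damping}), we obtain
\begin{equation}\label{bern}
|\partial^\gamma q(x)|\le\delta(x)^{-\gamma}|q(x)|,\qquad q\in\mathcal P,\ x\in V.
\end{equation}
Let $B(x,t)$ be the box centered at $x$ with half-sides $t\delta_j(x)$, and let $c_0=1/(4d)$. By Taylor's formula, $|q-q(x)|\le|q(x)|/2$ on $B(x,c_0)$ for all $q\in\mathcal P$. So this box lies in $V$, and on it each $\delta_j$ is within a factor $3$ of $\delta_j(x)$.

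Choose a maximal family of disjoint boxes $B(x^\nu,c_0/20)$. Then the boxes $R_\nu=B(x^\nu,c_0/2)$ cover $V$. Intersecting boxes have comparable sides, so by comparing volumes we see that each $R_\nu$ meets at most $C$ others. Hence the sets $R_\nu'=R_\nu\setminus\bigcup_{\nu'<\nu}R_{\nu'}$ form a partition of $V$ into sets of bounded complexity. Put $D_\nu=D(x^\nu)$.

{\bf Estimates on one box.}\\
Rescale $R_\nu$ to the unit cube. The amplitude $a\chi_{R_\nu'}$ becomes $D_\nu^z\delta(x^\nu)^{-\alpha/n}\widetilde a$, where $\widetilde a$ is bounded by $C$ and has variation at most $C$ on every line. By (\ref{bern}), the new phase satisfies $|\partial_i\partial_j\widetilde S|\geq cD_\nu$ for all $i\neq j$.

Let $\mathcal A(\theta)$ be the norm of the form with phase $\widetilde S$ and amplitude $\widetilde a$ on the product of the spaces $L^{1/(1-\theta_j)}$. Trivially $\mathcal A(\be_j)\le C$. If we freeze all variables except $x_i$ and $x_j$, then by Lemma \ref{vdc} the $TT^*$ kernel is bounded by $C(1+D_\nu|x_i-x_i'|)^{-1}$. Thus, for small $\epsilon>0$,
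$$\mathcal A\big(\tfrac12(\be_i+\be_j)\big)\le C_\epsilon\min\{1,D_\nu^{-1/2+\epsilon}\}.$$
Now $\alpha/n$ is a convex combination of the $\be_j$ and the three points $\frac12(\be_i+\be_j)$, $1\le i<j\le3$, in which each of these three points has weight $1/n$. We apply multilinear interpolation and undo the rescaling, which gives a factor $C\delta(x^\nu)^{\alpha/n}$. The contribution of $R_\nu'$ is therefore at most
\begin{equation}\label{onebox}
CD_\nu^z\min\{1,D_\nu^{-\frac3n(\frac12-\epsilon)}\}\prod_j\|f_j\|_{L^{p_j}(R_{\nu,j})}\le C\langle D_\nu\rangle^{-c}\prod_j\|f_j\|_{L^{p_j}(R_{\nu,j})},
\end{equation}
where $R_{\nu,j}$ are the sides of $R_\nu$.

{\bf Summation over the boxes.}\\
We claim that for each integer $k$, a line $\ell$ meets at most $C$ boxes with $2^k\le D_\nu<2^{k+1}$. Together with (\ref{onebox}) and Lemma \ref{schur}, this proves the theorem.

Suppose that $\ell$ has direction $\be_j$ and meets $V$. The restrictions to $\ell$ of the members of $\mathcal P$ have at most $C$ complex zeros in all. By the formula for the logarithmic derivative of a polynomial, each $x\in\ell\cap V$ satisfies $|x_j-\zeta|\le A\delta_j(x)$ for one of these zeros $\zeta$. Let $x,x'\in\ell\cap V$ correspond to the same zero, with $\delta_j(x')\le\delta_j(x)$. Then $|x_j-x_j'|\le2A\delta_j(x)$. Taylor's formula at $x$ gives $|\partial_j^mq(x')|\le C\delta_j(x)^{-m}|q(x)|$ for $q\in\mathcal P$ and $m\geq0$. Taylor's formula at $x'$ then gives, for every $i$,
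$$|\partial_iq(x)|\le\sum_{m\le A}|\partial_i\partial_j^mq(x')||x_j-x_j'|^m\le\frac1{\delta_i(x')}\sum_{m\le A}|\partial_j^mq(x')||x_j-x_j'|^m\le\frac{C|q(x)|}{\delta_i(x')}.$$
Consequently $\delta_i(x')\le C\delta_i(x)$ for all $i$, and $|\partial^\alpha S(x')|\le C|\partial^\alpha S(x)|$. If moreover $D(x')\approx D(x)$, then $\delta_i(x')\approx\delta_i(x)$ for all $i$, since every $\alpha_i$ is positive.

Thus the boxes under consideration which correspond to one zero have comparable sides and lie in a bounded dilate of any one of them. The boxes $B(x^\nu,c_0/20)$ are disjoint, so the claim follows.
\end{proof}

\section{Estimates Below the Endpoint}

\hspace{.5cm}In this section $n\geq3$ and $\|S\|_{C^{n+1}}\le M$. We shall argue by induction on the order of a nonvanishing derivative $\partial^\beta S$. The regions which occur may have many components, so we use the following class.

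\begin{defn}\label{adm}
Let $|\beta|\le n$, let $\rho\le1$ be a power of $2$, and let $h\geq\rho^{n-|\beta|}$. A set $\Omega\subset[0,1)^d$ is $(\beta,h,\rho)$-admissible with constant $A$ if

{\rm(i)} $h/A\le|\partial^\beta S|\le Ah$ on $\Omega$;

{\rm(ii)} $\Omega\cap Q$ is semialgebraic of complexity at most $A$ for every dyadic cube $Q$ of side $\rho$;

{\rm(iii)} whenever $\beta_j>0$, a line in the direction $\be_j$ meets at most $A$ of these sets $\Omega\cap Q$.
\end{defn}

We write $\Lambda_\Omega$ for the form (\ref{form}) with the integration restricted to $\Omega$. Let $|g_j|\le\chi_{E_j}$ with $E_j\subset[0,1]$ and $m_j=|E_j|>0$. Let $\mu$ be the normalized Lebesgue measure on $E_1\times\dots\times E_d$.

\begin{theorem}\label{sub}
Let $\beta$ have at least two nonzero entries, and let $s>0$ and $\tau\geq0$ satisfy $s|\beta|+\tau<1$. If the nonzero entries of $\beta$ are exactly $1$ and $2$, assume also $s\le1/4$. Then, for every $(\beta,h,\rho)$-admissible set $\Omega$ with constant $A$,
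\begin{equation}\label{subest}
|\Lambda_\Omega(g_1,\dots,g_d)|\le C\,m_1\cdots m_d\,(\lambda hm^\beta)^{-s}\mu(\Omega)^\tau,
\end{equation}
where $C$ depends only on $d,n,M,A,s$ and $\tau$.
\end{theorem}

\begin{proof}
Case I. After a permutation, $\beta=(1,l,0,\dots,0)$.

Write the variables as $(x,y,z)$ with $z\in\bR^{d-2}$, and fix $z$. Let $\Omega^z$ be the slice of $\Omega$ and put $\mu_z=|\Omega^z\cap(E_1\times E_2)|/(m_1m_2)$. Let $\Gamma$ run over the connected components of the slices of the sets $\Omega\cap Q$. The projections $I_\Gamma$ and $J_\Gamma$ of $\Gamma$ to the two axes are intervals. By (ii) and (iii), each of these two families has bounded overlap.

Theorem \ref{bilinear} applies on every rectangle $I\times J\subset\Gamma$. Only the extra assumption for $l=1$ has to be checked. We have $|S_{xy}|\le Ah$ and $|J|^{n-1}|\partial_y^{n-1}S_{xy}|\le M\rho^{n-1}\le Mh$. As $n-1\geq2$, the assumption follows from the usual inequality for intermediate derivatives.

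We pass from rectangles to $\Gamma$ in the manner of Christ and Kiselev \cite{CK}. We may assume that $E_1\cap I_\Gamma$ and $E_2\cap J_\Gamma$ have positive measure. Bisect $I_\Gamma$ repeatedly with respect to the measure of $E_1$, and $J_\Gamma$ with respect to that of $E_2$. This gives $4^k$ open rectangles of generation $k$. A monotone arc meets at most $2^{k+1}$ of them, so at most $C2^k$ of them meet $\partial\Gamma$. Hence the maximal rectangles contained in $\Gamma$ cover $\Gamma\cap(E_1\times E_2)$ up to a null set, and at most $C2^k$ of them are of generation $k$.

Let $\mathcal R_k$ be the family of all maximal rectangles of generation $k$, for all $\Gamma$. For $R=I\times J$ put $a_R=|E_1\cap I|$ and $b_R=|E_2\cap J|$. Then
$$\sum_{\mathcal R_k}a_R\le Cm_1,\qquad\sum_{\mathcal R_k}b_R\le Cm_2,\qquad\sum_{\mathcal R_k}a_Rb_R\le Cm_1m_2\min\{2^{-k},\mu_z\}.$$
By Theorem \ref{bilinear} and H\"older's inequality, the contribution of $\mathcal R_k$ is at most
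$$C(\lambda h)^{-s}\sum_{\mathcal R_k}(a_Rb_R)^{1-s|\beta|}a_R^{ls}b_R^s\le Cm_1m_2(\lambda hm^\beta)^{-s}\min\{2^{-k},\mu_z\}^{1-s|\beta|}.$$
The sum of the last factor over $k\geq0$ is at most $C\mu_z^\tau$. Integration in $z$ and Jensen's inequality give (\ref{subest}).

Case II. $\beta$ is not of the above form.

We use induction on $|\beta|$. Below, $j$ runs over the indices with $\beta_j>0$. Each $\beta-\be_j$ has at least two nonzero entries. If these are exactly $1$ and $2$, then $|\beta|=4$, and so $s<1/4$. Thus the induction hypothesis applies to $\beta-\be_j$ with the parameters $s$ and $\tau+s+\epsilon$, for a small $\epsilon>0$.

Put $\phi_j=\partial^{\beta-\be_j}S$ and $\Phi=\max_j|\phi_j|$. For $t\in2^{\mathbb Z}$, let $\rho_t=\min\{\rho,t\}$. On each dyadic cube of side $\rho_t$, let $\phi_{j,t}$ be the Taylor polynomial of $\phi_j$ of degree $n-|\beta|$ at the center. Then, for some $C_0\geq1$,
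$$|\phi_j-\phi_{j,t}|\le C_0\rho_t^{\,n-|\beta|+1}\le C_0ht.$$
The sets $V_t=\{x\in\Omega:\max_j|\phi_{j,t}(x)|\le4C_0ht\}$ satisfy
$$\Omega\cap\{\Phi\le3C_0ht\}\subset V_t\subset\Omega\cap\{\Phi\le5C_0ht\}\subset V_{2t}.$$
A line in the direction $\be_j$ meets $\Omega$ in at most $C$ intervals of length at most $\rho$, and $|\partial_j\phi_j|\geq h/A$ on them. So its intersection with $V_{2t}$ lies in at most $C$ intervals of length $C\rho_t$. In particular $\bigcap_tV_t$ is null, and $\mu(V_{2t})\le Ct/m_j$.

Partition $V_{2t}\setminus V_t$ into sets $\Omega_{t,j}$ according to the first $j$ with $|\phi_{j,t}|>4C_0ht$. On $\Omega_{t,j}$ we have $3C_0ht\le|\phi_j|\le10C_0ht$. Also $ht\geq\rho_t^{\,n-|\beta|+1}$. By the preceding paragraph, $\Omega_{t,j}$ is $(\beta-\be_j,ht,\rho_t)$-admissible with a constant independent of $t$. The induction hypothesis gives
$$|\Lambda_{\Omega_{t,j}}(g_1,\dots,g_d)|\le Cm_1\cdots m_d(\lambda hm^\beta)^{-s}\mu(\Omega)^\tau\Big(\frac t{m_j}\Big)^{-s}\min\Big\{1,\frac t{m_j}\Big\}^{s+\epsilon}.$$
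Summing over $t$ and $j$, we obtain (\ref{subest}).
\end{proof}

\section{Proof of Theorem \ref{main}}

\hspace{.5cm}Recall that $d\geq3$ and all $\alpha_j\geq1$. We may assume that $\lambda$ is large and that the $f_j$ are bounded. It is enough to treat one dyadic cube $Q_0$ whose side $r_*$ is small in terms of $M$. Put
$$\phi_j=\partial^{\alpha-\be_j}S,\qquad\Phi=\max_j|\phi_j|.$$
Let $L\geq1$ be a Lipschitz constant for all $\phi_j$ with respect to the maximum norm, and let $K=4L(L+1)$. We denote the side length of a cube $Q$ by $r=r(Q)$ and its sides by $Q_j$.

Let $\cW$ be the family of maximal dyadic cubes $Q\subset Q_0$ with $\inf_Q\Phi\geq Kr$. Since $|\partial_j\phi_j|\geq1$, these cubes cover $Q_0$ up to a null set. By maximality, $Kr\le\Phi\le Cr$ on $Q\in\cW$. The set
$$T(Q)=\{j:|\phi_j|\geq r\textrm{ on }Q\}$$
is nonempty, because $K\geq L+1$. A line $\ell$ in the direction $\be_i$ has two properties:

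(a) for each $r$, it meets at most $C$ cubes of $\cW$ of side $r$;

(b) it meets at most $C$ cubes $Q\in\cW$ with $i\notin T(Q)$.\\
Property (a) holds because $|\phi_i|\le Cr$ on these cubes. For (b), note that $|\phi_i|\le(L+1)r\le\Phi/(4L)$ on $Q$ when $i\notin T(Q)$. If $x,x'\in\ell$ lie in two such cubes, then
$$|\Phi(x)-\Phi(x')|\le L|x_i-x_i'|\le L|\phi_i(x)-\phi_i(x')|\le\tfrac14\big(\Phi(x)+\Phi(x')\big).$$
So the two cubes have comparable sides, and (b) follows from (a).

For $j\in T(Q)$, the cube $Q$ is $(\alpha-\be_j,r,r)$-admissible. Let $|g_i|\le\chi_{E_i}$, where $E_i\subset Q_i$ has measure $m_i$, and put $X=\lambda m^\alpha$. Theorem \ref{sub} gives
\begin{equation}\label{cube}
|\Lambda_Q(g_1,\dots,g_d)|\le Cm_1\cdots m_d\,(Xr/m_j)^{-s},\qquad j\in T(Q).
\end{equation}
This always holds for $s=1/n$. It holds for all $s<1/(n-1)$ unless the nonzero entries of $\alpha-\be_j$ are exactly $1$ and $2$. The next lemma shows that any exponent above $1/n$ on the separate cubes gives the endpoint estimate for their union.

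\begin{lemma}\label{sum}
Let $f_1,\dots,f_d$ be given, and let $\cW'\subset\cW$ and $1/n<s<1/(n-1)$. Suppose that
\begin{equation}\label{hyp}
|\Lambda_Q(g_1,\dots,g_d)|\le Cm_1\cdots m_d\,X^{-s}
\end{equation}
whenever $Q\in\cW'$, $|g_j|\le\chi_{E_j}$, $E_j\subset Q_j\cap\{f_j\neq0\}$ and $X\geq1$. Then
$$\sum_{Q\in\cW'}|\Lambda_Q(f_1,\dots,f_d)|\le C\lambda^{-1/n}\prod_j\|f_j\|_{p_j}.$$
\end{lemma}

\begin{proof}
We may assume that $T(Q)=T$ is the same for all $Q\in\cW'$. Apply Lemma \ref{rank} to $f_j$, and call the resulting sets $E^j_\nu(I)$. Fix $Q$ and $\nu=(\nu_1,\dots,\nu_d)$ with $2^{\nu_j}\le r$. Let $g_j$ be the restriction of $f_j$ to $E^j_{\nu_j}(Q_j)$, divided by the supremum of its modulus. The right sides of (\ref{cube}) and (\ref{hyp}) increase with each $m_j$, so we may use them with $m_j=2^{\nu_j}$. Put $\kappa=\max_{j\in T}r/m_j\geq1$. By (\ref{cube}) with $s=1/n$, the trivial estimate and (\ref{hyp}),
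$$|\Lambda_Q(g_1,\dots,g_d)|\le C\lambda^{-1/n}\min\{\kappa^{-1/n},X^{1/n},X^{1/n-s}\}\prod_jm_j^{1/p_j}.$$
Define
$$X^*=\lambda\prod_{j\in T}r^{\alpha_j}\prod_{j\notin T}2^{\nu_j\alpha_j}.$$
Since $X\le X^*\le\kappa^nX$, the above minimum is at most $G(Q,\nu)=\kappa^{-c}\langle X^*\rangle^{-c}$ for some $c>0$. By Lemma \ref{rank}(ii),
$$\sum_{Q\in\cW'}|\Lambda_Q(f_1,\dots,f_d)|\le C\lambda^{-1/n}\sum_{Q,\nu}G(Q,\nu)\prod_j\|f_j\|_{L^{p_j}(E^j_{\nu_j-1}(Q_j))}.$$

It remains to check the assumption of Lemma \ref{schur} for the sets $\prod_jE^j_{\nu_j-1}(Q_j)$. Fix a line $\ell$ in the direction $\be_i$, with coordinates $x_j$ for $j\neq i$. If $\ell$ meets such a set, then for $j\neq i$ the side $Q_j$ is the dyadic interval of length $r$ containing $x_j$. Hence $\nu_j$ is determined by $r$. By Lemma \ref{rank}(iii), it is a nondecreasing function of $r$.

If $i\notin T$, then by (b) only $C$ cubes occur. For each of them $X^*$ is a geometric sequence in $\nu_i$, so $\sum_{\nu_i}\langle X^*\rangle^{-c}\le C$.

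If $i\in T$, then $X^*$ does not depend on $\nu_i$, and $\sum_{\nu_i}\kappa^{-c}\le\sum_{\nu_i}(2^{\nu_i}/r)^c\le C$. Moreover $X^*$ is now a function of $r$ alone, and $X^*/r$ is nondecreasing. By (a), the sum of $\langle X^*\rangle^{-c}$ over the cubes which occur is at most $C$.
\end{proof}

We can now prove Theorem \ref{main}.\\

\begin{proof}
Case I. $\alpha$ is not a permutation of $(1,1,2)$.

Then (\ref{cube}) holds for all $s<1/(n-1)$. Since $T(Q)\neq\emptyset$ and $m_j\le r$, it implies (\ref{hyp}). Lemma \ref{sum} with $\cW'=\cW$ gives the theorem. Only $n+1$ derivatives of $S$ have been used.

Case II. $\alpha=(1,1,2)$.

We take $N=10^6$ and normalize $\|f_1\|_{4/3}=\|f_2\|_{4/3}=\|f_3\|_2=1$. The desired bound is $C\lambda^{-1/4}$. Let $r_0$ be the power of $2$ with $\frac12\lambda^{-\eta/100}<r_0\le\lambda^{-\eta/100}$. Let $\cW'$ consist of the cubes of $\cW$ of side at least $r_0$, and let $\Omega$ be their union.

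{\bf The complement of $\Omega$.}\\
The set $Q_0\setminus\Omega$ is a union of dyadic cubes $Q$ of side $r_0$ on which $\Phi\le Cr_0$. A line meets at most $C$ of them. On such a cube, let $P$ be the Taylor polynomial of $S$ of degree $N-1$. Then $|\partial^\alpha P|\geq1/2$ on $Q$. Since $\lambda r_0^N\le1$, the function $e^{i\lambda(S-P)}$ has bounded $C^4$ norm on $3Q$ after rescaling to unit size. After multiplication by a smooth cut-off, it has a Fourier series whose coefficients have $\ell^1$ norm at most $C$. Each exponential can be absorbed into the $f_j$. So Theorem \ref{poly} gives
$|\Lambda_Q(f_1,f_2,f_3)|\le C\lambda^{-1/4}\prod_j\|f_j\|_{L^{p_j}(Q_j)}$,
and we sum by Lemma \ref{schur}.

{\bf Large values of $f_1$ or $f_2$.}\\
To estimate $\Lambda_\Omega$, we split $f_1$ and $f_2$ at the height $\lambda^\eta$. The large parts are supported in sets of measure at most $\lambda^{-\eta}$. Suppose that $f_2$ has such a support; the case of $f_1$ is symmetric. We check (\ref{hyp}) for $Q\in\cW'$ with $s=\frac14+\frac\eta8$, noting that $1\le X\le\lambda$.

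If $3\in T(Q)$, then (\ref{cube}) holds for all $s<1/3$. If $2\in T(Q)$, we use (\ref{cube}) with $s=1/4$ and $r/m_2\geq\lambda^{\eta/2}\geq X^{\eta/2}$. If $1\in T(Q)$, then $|\partial_2\partial_3^2S|\geq r$ on $Q$. We freeze $x_1$ and apply Theorem \ref{small}, using $\lambda rm_2m_3^2\geq X$. Thus Lemma \ref{sum} gives the desired bound.

{\bf Small values of $f_1$ and $f_2$.}\\
Now assume $|f_1|,|f_2|\le\lambda^\eta$. Write $x=(x_1,x_2)$, $y=x_3$ and $F(x)=f_1(x_1)f_2(x_2)$. Divide $\Omega$ into dyadic cubes of side $\epsilon\approx\lambda^{-100\eta}$.

On a cube where $|\phi_3|\geq\epsilon$, we apply Theorem \ref{sub} with $\beta=(1,1,1)$ and $s=3/10$, after decomposing $f_3$ by Lemma \ref{rank}. All such cubes together contribute at most
$$C\epsilon^{-3}\lambda^{2\eta}(\lambda\epsilon)^{-3/10}\sum_{\nu\le0}2^{\nu(\frac7{10}-\frac12)}\le C\lambda^{-\frac3{10}+332\eta}\le C\lambda^{-1/4}.$$

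On the remaining cubes $|\phi_3|\le C\epsilon$. For each dyadic interval $J$ of length $\epsilon$, let $A_J\times J$ be the union of the remaining cubes with third side $J$. Each $x$ belongs to at most $C$ of the sets $A_J$. For measurable $A\subset A_J$, put $\Psi_A(y)=\int_Ae^{i\lambda S(x,y)}F(x)\,dx$. It suffices to prove
\begin{equation}\label{goal}
\sum_J\|\Psi_{A_J}\|_{L^2(J)}^2\le C\lambda^{-1/2}.
\end{equation}
The set $A\times J$ meets at most $r_0^{-2}$ cubes $Q\in\cW'$. None of them has $3\in T(Q)$, so on each of them $|S_{x_1yy}|\geq r_0$ or $|S_{x_2yy}|\geq r_0$. By (\ref{L43}) in one variable and Minkowski's inequality in the other,
\begin{equation}\label{piece}
\|\Psi_A\|_{L^2(J)}\le Cr_0^{-2}(\lambda r_0)^{-1/4}\|F\chi_A\|_{4/3}\le C\lambda^{-\frac14+3\eta}|A|^{3/4}.
\end{equation}

Let $\tau>0$ be small in terms of $M$, and let $r_*$ be small in terms of $M$ and $\tau$. Suppose first that $|\partial_1\phi_3|\geq\tau$ or $|\partial_2\phi_3|\geq\tau$ at the center of $Q_0$. Then $|A_J|\le C\epsilon$, and so $\sum_J|A_J|^{3/2}\le C\epsilon^{1/2}$. In this case (\ref{goal}) follows from (\ref{piece}).

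Otherwise $|\partial_1\phi_3|,|\partial_2\phi_3|\le2\tau$ and $|\partial_y\phi_3|\geq1/2$ on $3Q_0$. We may assume that some $A_J$ is nonempty. Then, for every $x$ in the base $B$ of $Q_0$, the equation $\phi_3(x,y)=0$ has a unique solution $y=Y(x)$ with $(x,y)\in3Q_0$. It satisfies $|\nabla Y|\le C\tau$ and $\|Y\|_{C^4}\le C$, with $C$ depending only on $M$. Subtracting a multiple of $y^3$ from $S$ affects neither the $\phi_j$ nor (\ref{goal}). So we may assume $|S_{yyy}|\le Cr_*$ on $3Q_0$. Define $\omega(x)=S_{yy}(x,Y(x))$. By the chain rule,
$$\partial_1\partial_2\omega=\partial^\alpha S+O(\tau)+O(r_*),$$
and therefore $|\partial_1\partial_2\omega|\geq1/4$ on $B$. On $A_J\times J$ we have $|y-Y(x)|\le C\epsilon$, and hence $|S_{yy}(x,y)-\omega(x)|\le C_1\epsilon$.

Let $B_k=\{x\in B:k\le\omega(x)/(4C_1\epsilon)<k+1\}$. Theorem \ref{bilinear}(i) gives $|\int_Be^{i\xi\omega}|\le C|\xi|^{-1/2}$. By Fourier inversion of a Schwartz majorant of an interval, this implies $|B_k|\le C\epsilon^{1/2}$. We write $\Psi_{A_J}=\sum_k\Psi_{A_J\cap B_k}$ and expand the squares in (\ref{goal}). By (\ref{piece}), the terms with $|k-k'|\le1$ contribute at most
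$$C\lambda^{-\frac12+6\eta}\sum_{J,k}|A_J\cap B_k|^{3/2}\le C\lambda^{-\frac12+6\eta}\epsilon^{1/4}\le C\lambda^{-1/2}.$$
In the other terms, $|S_{yy}(x,y)-S_{yy}(x',y)|\geq|\omega(x)-\omega(x')|/2$ for $y\in J$. By Lemma \ref{vdc}, they contribute at most $C\lambda^{-1/2}$ times
\begin{equation}\label{energy}
\int_B\int_B\frac{|F(x)||F(x')|}{|\omega(x)-\omega(x')|^{1/2}}\,dxdx'=C\int_\bR\Big|\int_Be^{i\xi\omega(x)}|F(x)|\,dx\Big|^2\frac{d\xi}{|\xi|^{1/2}}.
\end{equation}
By Lemma \ref{rank}, on the sides of $B$ we can write $|f_j|=\sum_\nu a_j(\nu)2^{-3\nu/4}g_{j,\nu}$ for $j=1,2$. Here $a_j\geq0$, $\|a_j\|_{\ell^{4/3}}\le C$, $|g_{j,\nu}|\le1$, and $g_{j,\nu}$ is supported in a set of measure at most $2^\nu$. Theorem \ref{bilinear}(i) and the trivial estimate give
$$|\xi|^{1/4}\Big|\int_Be^{i\xi\omega}|F|\Big|\le C\sum_k(a_1*a_2)(k)\,\langle2^k|\xi|\rangle^{-1/4}.$$
By Young's inequality, (\ref{energy}) is at most $C\|a_1*a_2\|_{\ell^2}^2\le C$. This proves (\ref{goal}) and finishes the proof of the theorem.
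\end{proof}

\section{Applications}

\hspace{.5cm}Our first application concerns the multilinear sublevel set operators of \cite{CCW}, \cite{PSS} and \cite{CW}.

\begin{theorem}
Let $f_j\geq0$, $t\in\bR$ and $\epsilon>0$. Under the assumptions of Theorem {\rm\ref{main}},
$$\int_{\{x\in[0,1]^d:\,|S(x)-t|\le\epsilon\}}\prod_jf_j(x_j)\,dx\le C\epsilon^{1/n}\prod_j\|f_j\|_{p_j}.$$
For the same $\alpha$ and any real polynomial $S$,
$$\int_{\{x\in\bR^d:\,|S(x)-t|\le\epsilon\}}|\partial^\alpha S(x)|^{1/n}\prod_jf_j(x_j)\,dx\le C\epsilon^{1/n}\prod_j\|f_j\|_{p_j},$$
where $C$ depends only on $\alpha$ and the degree of $S$.
\end{theorem}

\begin{proof}
We may assume that the $f_j$ are bounded and compactly supported. Choose a Schwartz function $\psi\geq\chi_{[-1,1]}$, and express $\psi((S-t)/\epsilon)$ by the Fourier inversion formula. By Theorem \ref{main} or Theorem \ref{poly}, the left side is at most
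$C\int|\widehat\psi(\xi)||\xi/\epsilon|^{-1/n}d\xi\,\prod_j\|f_j\|_{p_j}$.
The integral converges because $n>1$.
\end{proof}

Next let $S$ be real-valued and smooth near the origin. Its reduced Newton polyhedron $\mathcal N(S)$ is the convex hull of the sets $\gamma+[0,\infty)^d$, where $\gamma$ has at least two nonzero entries and $\partial^\gamma S(0)\neq0$. We obtain the exact decay rate without any nondegeneracy condition on the faces.

\begin{theorem}
Let $\alpha$ be a point, not necessarily integral, of a compact face of $\mathcal N(S)$ all of whose vertices have at least three nonzero entries. Define $n$ and $p_j$ by {\rm(\ref{exponents})}. If $\varphi\in C_0^\infty$ is supported sufficiently near the origin and $\varphi(0)\neq0$, then for large $\lambda$
$$\sup_{\|f_j\|_{p_j}\le1}\Big|\int e^{i\lambda S(x)}\varphi(x)\prod_jf_j(x_j)\,dx\Big|\approx\lambda^{-1/n}.$$
\end{theorem}

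\begin{proof}
If $\alpha$ is a vertex, the upper bound follows from Theorem \ref{main} after we rescale a small cube and expand $\varphi$ in a Fourier series. In general, write $\alpha=\sum_kt_k\alpha^{(k)}$ as a convex combination of vertices, and interpolate with the weights $t_k|\alpha^{(k)}|/n$.

For the lower bound, choose $w\in(0,\infty)^d$ with $w\cdot\alpha=1$ and $w\cdot\gamma\geq1$ on $\mathcal N(S)$. The Taylor series of
$\widetilde S(x)=S(x)-\sum_jS(x_j\be_j)+(d-1)S(0)$
contains only monomials with exponents in $\mathcal N(S)$. By Taylor's formula of a high order, $\lambda|\widetilde S|\le1/10$ on the box with sides $I_j=[0,c\lambda^{-w_j}]$, if $c$ is small. Take $f_j(t)=|I_j|^{-1/p_j}e^{-i\lambda S(t\be_j)}\chi_{I_j}(t)$. For large $\lambda$, the form then has modulus at least $c'\prod_j|I_j|^{\alpha_j/n}\approx\lambda^{-1/n}$.
\end{proof}

\noindent{\bf Remark.} None of the exponents in Theorem \ref{main} can be lowered. Suppose that (\ref{endpoint}) holds for $S=x^\alpha$ with exponents $q_j\geq1$ in place of $p_j$. If $\alpha_j>0$, take $f_j=\chi_{[0,\lambda^{-1/\alpha_j}]}$ and $f_i=1$ for $i\neq j$. Letting $\lambda\to\infty$, we get $1-1/q_j\geq\alpha_j/n$, that is, $q_j\geq p_j$.

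\end{document}
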